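\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\lec}{\lesssim}
\newcommand{\uv}{\underline{v}}
\newcommand{\ov}{\overline}
\newcommand{\LR}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[One-pass theorem for the Klein--Gordon equation]{A one-pass theorem for the nonlinear Klein--Gordon equation at low powers and near excited states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a one-pass theorem for the focusing Klein--Gordon equation near any nondegenerate static solution, whatever its energy and Morse index: a solution which is close to its orbit at two times stays close in between. No symmetry is assumed. The admissible powers include the cubic one in three dimensions and the whole range $1<p\le 1+4/d$ in dimensions $d\le4$. It follows that there are no homoclinic or heteroclinic orbits, and that the ninefold classification slightly above the ground state energy persists at mass-subcritical powers, with global existence in place of scattering.
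\end{abstract}

\maketitle

\section{Introduction}

We study the focusing Klein--Gordon equation for a real scalar field on $\R^{1+d}$,
\begin{equation}\label{KG}
 \ddot u-\Delta u+u=f(u):=|u|^{p-1}u,\qquad \vec u:=(u,\dot u)\in\HH:=H^1\times L^2 .
\end{equation}
Throughout the paper the power satisfies
\begin{equation}\label{range}
 1<p<\infty\ \ (d=1),\qquad 1<p\le5\ \ (d=2),\qquad 1<p\le \tfrac d{d-2}\ \ (d\ge3).
\end{equation}
This covers $d=p=3$, as well as every $p\le1+4/d$ if $d\le4$. The free and the full energy densities are
\[
 e_0:=\dot u^2+|\nabla u|^2+u^2,\qquad e:=\frac{e_0}2-\frac{|u|^{p+1}}{p+1},
\]
and we write $\|\vec u\|_{\HH(\Omega)}^2:=\int_\Omega e_0\,dx$. The energy $E(\vec u)=\int e\,dx$ and the momentum $P(\vec u)=\LR{\dot u|\nabla u}$ are conserved, where $\LR{\cdot|\cdot}$ is the inner product of $L^2$.

A \emph{static solution} is a nonzero $Q\in H^1$ with $-\Delta Q+Q=f(Q)$. The positive radial one is the ground state. For $d\ge2$ there are infinitely many others, the excited states \cite{BL}. Let $G$ be the group generated by the Euclidean motions and the change of sign, and put
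\[
 \vec Q:=(Q,0),\quad \cS:=G\vec Q,\quad d_Q(t):=\operatorname{dist}_\HH(\vec u(t),\cS),\quad L_+:=-\Delta+1-f'(Q).
\]
We call $Q$ \emph{nondegenerate} if $\ker L_+$ is spanned by the infinitesimal translations and rotations of $Q$. All results below also hold in the \emph{radial setting}. There every function is radial, $G=\{\pm1\}$, and nondegeneracy means that $L_+$ has no radial kernel. The ground state is nondegenerate \cite{Kw,CGNT}, and so are the nonradial excited states studied in \cite{AMW}. The radial condition is closely tied to the uniqueness of radial excited states, for which see \cite{CLS,Tang}.

A one-pass theorem says that a solution which has been ejected from a small neighborhood of $\cS$ never comes back. Nakanishi and Schlag introduced this principle for the ground state with $d=p=3$ \cite{NS1,NS2,NSbook}. With Krieger, they extended it to even solutions with $d=1$, $p>5$ \cite{KNS1}, and to the nonradial energy-critical wave equation \cite{KNS2}. A recent version for the Zakharov system is in \cite{GN}. For \eqref{KG}, the known proofs integrate a localized virial identity whose main term is
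\[
 K_2(u)=\|\nabla u\|_2^2-\frac{d(p-1)}{2(p+1)}\|u\|_{p+1}^{p+1}.
\]
The sign of $K_2$ is supplied by the variational characterization of the ground state \cite{IMN}. That information is lost at higher energies. It is also lost for $p<1+4/d$, since $K_2$ then takes both signs arbitrarily close to $0$.

To our knowledge, no one-pass theorem has been available for \eqref{KG} when $p\le1+4/d$, nor near an excited state for any $p$. For low powers on the line there are numerical studies \cite{BCS} and a theory of the solutions which remain near the ground state \cite{KMM,LL}; see also \cite{CDKP} for the quartic equation. For \emph{massless} waves with a potential, Jia, Liu, Schlag and Xu \cite{JLSX} proved a one-pass theorem for excited states by means of the channels of energy of \cite{DKM}. Those channels do not exist for \eqref{KG}, whose waves are slower than light.

Our main result removes both restrictions. Set $\cE(u):=\max(E(\vec u)-E(\vec Q),0)^{1/2}$.

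\begin{thm}\label{thm:main}
Assume \eqref{range} and let $Q$ be a nondegenerate static solution. There are $\delta_*,k,C>0$ such that every solution on an interval $[T_1,T_2]$ with $d_Q(T_1),d_Q(T_2)\le\delta_*$ satisfies
\begin{equation}\label{onepass}
 d_Q(t)\le C\big[\cE(u)+e^{-k(t-T_1)/2}d_Q(T_1)+e^{-k(T_2-t)/2}d_Q(T_2)\big]
\end{equation}
on $[T_1,T_2]$. In particular, $d_Q(t)\lec\max(d_Q(T_1),d_Q(T_2))$ on that interval.
\end{thm}

The obstruction to a return is that a definite amount of energy is carried away at a definite speed.

\begin{thm}\label{thm:rad}
Under the same hypotheses there is $\delta_H>0$ such that for every $M$ one can find $\eta\in(0,\delta_H)$ with the following property. Let $u$ be a solution on $[T_1,T_2]$ with $d_Q(T_1)\le\eta$ and $\|\vec u(T_2)\|_\HH\le M$. Suppose that $d_Q$ reaches the value $\delta_H$ for the first time at some $t_0\le T_2-1/\eta$. Then
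\[
 \|\vec u(T_2)\|_{\HH(|x-x_0|>\eta(T_2-t_0))}\ge\eta\qquad\text{for all }x_0\in\R^d .
\]
\end{thm}

Let $(T_-,T_+)$ denote the maximal existence interval of $u$.

\begin{cor}\label{cor:homo}
Let $Q$ be nondegenerate, and let $u$ be a nonstatic solution with $\liminf_{t\to T_-}d_Q(t)=0$. Then $T_-=-\infty$, and $\vec u(t)$ converges exponentially to a point of $\cS$ as $t\to-\infty$. There is no sequence $t_n\to T_+$ along which $\vec u(t_n)$ is precompact modulo translations. In particular, no nonconstant orbit leads from $Q$ to a static or time-periodic solution.
\end{cor}

For the ground state we obtain the classification of \cite{NS1,NS2,KNS1} in the whole range \eqref{range}. Let $K(\varphi):=\|\varphi\|_{H^1}^2-\|\varphi\|_{p+1}^{p+1}$.

\begin{cor}\label{cor:nine}
Let $Q$ be the ground state. There is $\e>0$, with $C\e<\delta_*$, such that every solution with $E(\vec u)<E(\vec Q)+\e^2$ has exactly one of the following behaviors as $t\to T_+$:
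\begin{itemize}
\item[(B)] $T_+<\infty$, and eventually $d_Q(t)>\delta_*$ and $K(u(t))<0$;
\item[(G)] $T_+=\infty$, and eventually $d_Q(t)>\delta_*$ and $K(u(t))\ge0$;
\item[(T)] $T_+=\infty$, and $\limsup_{t\to\infty}d_Q(t)\le C\e$.
\end{itemize}
The same holds as $t\to T_-$. All nine combinations occur, and the data for each of the four which do not involve {\rm(T)} form a set with nonempty interior.
\end{cor}

We do not claim scattering in (G): for $p<1+4/d$ it is unknown or false even for small data in $\HH$. Degenerate static solutions are not covered, and $\delta_*$ is obtained by compactness. The upper bounds in \eqref{range} serve to keep the analysis at the energy level and to provide the a priori bound of Lemma~\ref{lem:bound}.

The proof follows the plan of \cite{KNS2}. An ejection lemma describes the exit from $\cS$. The smallness of the momentum controls the position of a returning solution through a localized center of energy. A virial identity on an expanding region then connects the two ends of the orbit. The difference lies in what the virial identity is asked to do. We use it only to show that the center of energy of a half-space is convex in time up to a sublinear error (Lemma~\ref{lem:convex}), which is true at all energies. Almost homoclinic orbits therefore converge to a solution which leaves $Q$ exponentially and never sends energy away at a positive speed. Section~\ref{sec:tails} shows that such a solution has exponential tails, and Section~\ref{sec:rigid} shows by analytic continuation that it is static.

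Several tools are borrowed. The study of a limiting solution on the unstable manifold is in the spirit of \cite{DM}. Lemma~\ref{lem:convex} uses the sup-convolution \cite{LaLi} to move the cutoff to a place where the solution is small. Convex weights play a related role in $N$-body scattering \cite{Der}, and the inadequacy of a fixed cutoff also arises in recent work on nonradial blow-up \cite{Yang}. Lemma~\ref{lem:exp} is a Gaussian form of the decomposition of Enss \cite{Enss}. Section~\ref{sec:rigid} adapts the classical proofs of the absence of embedded eigenvalues, by Fourier division \cite{Hor} and by exponential weights \cite{FH}.

\section{The basic setup}

\subsection{The Cauchy problem}
By \eqref{range} we have $H^1\subset L^{2p}$, so $f:H^1\to L^2$ is Lipschitz on bounded sets. Hence \eqref{KG} is locally well-posed in $\HH$, with Lipschitz dependence on the data, and $\|\vec u(t)\|_\HH\to\infty$ at a finite endpoint of the lifespan. Finite speed of propagation holds, and the local conservation laws hold in the sense of distributions. We put
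\[
 \theta:=\min(1,p-1),\qquad c_p:=\frac12-\frac1{p+1},\qquad x=(x_1,x'),\qquad t_+:=\max(t,0).
\]
Implicit constants may depend on $d$, $p$, $Q$ and on a given bound for $\|\vec u\|_\HH$.

\begin{lem}\label{lem:slab}
Let $-\infty\le a<b\le\infty$ and $b-a\ge1$. If $\|\vec u(s)\|_{\HH(a<x_1<b)}$ is smaller than a constant depending only on $d$ and $p$, then for all $t$ in the lifespan
\[
 \|\vec u(t)\|_{\HH(a+|t-s|<x_1<b-|t-s|)}\lec\|\vec u(s)\|_{\HH(a<x_1<b)} .
\]
\end{lem}
\begin{proof}
Extend the data from the slab to $\R^d$ with comparable norm. By energy conservation the resulting small solution is global and its norm remains comparable to the initial one. It agrees with $u$ in the domain of dependence.
\end{proof}

The same extension shows that the Sobolev inequalities hold uniformly on such slabs. The next bound is due to Cazenave \cite{Caz}; we include the version for a finite interval.

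\begin{lem}\label{lem:bound}
If $u$ is a solution on $[T_1,T_2]$ with $\|\vec u(T_j)\|_\HH\le M$ for $j=1,2$, then $\|\vec u(t)\|_\HH\le C(M)$ on $[T_1,T_2]$.
\end{lem}
\begin{proof}
The function $h(t)=\|u(t)\|_2^2$ satisfies
\begin{equation}\label{levine}
 \ddot h=2\|\dot u\|_2^2-2K(u)=(p+3)\|\dot u\|_2^2+(p-1)\|u\|_{H^1}^2-2(p+1)E(\vec u).
\end{equation}
Evaluating at an interior maximum gives $h\lec1$. Since $\ddot h\ge-C$ and $\dot h(T_j)$ is bounded, we also have $|\dot h|\lec1$. Thus $Z:=1+\|\vec u\|_\HH$ obeys $\int_IZ^2dt\lec1$ whenever $|I|\le1$.

Next, $\|u\|_{p+1}^{p+1}\lec Z^2$ by conservation of energy, and this implies $\|u\|_{2p}^p\lec Z^3$. For $d\ge3$ use Sobolev and $p\le3$. For $d=2$ use $\|u\|_{2p}^{2p}\lec\|u\|_{p+1}^{p+1}\|\nabla u\|_2^{p-1}$ and $p\le5$. For $d=1$ use $\|u\|_\infty^{(p+3)/2}\lec\|u\|_{p+1}^{(p+1)/2}\|u_x\|_2\lec Z^2$. The linear energy inequality now gives $\frac d{dt}\log Z\lec Z^2$. We integrate this from a time $s\in[t-1,t]\cap[T_1,T_2]$ at which $Z(s)\lec1$.
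\end{proof}

\subsection{The linearized operator}
A static solution is bounded, decays exponentially together with its first two derivatives, and has $E(\vec Q)=c_p\|Q\|_{H^1}^2>0$. The essential spectrum of $L_+$ is $[1,\infty)$, and $\LR{L_+Q|Q}<0$. Let $-k_j^2$, $1\le j\le J$, be the negative eigenvalues, where $k_j>0$, and let $k:=\min k_j$. The orthonormal eigenfunctions $\rho_j$ and their gradients decay exponentially. For $\|v\|_{H^1}\lec1$,
\begin{equation}\label{Nest}
 N(v):=f(Q+v)-f(Q)-f'(Q)v\quad\text{satisfies}\quad\|N(v)\|_2\lec\|v\|_{H^1}^{1+\theta}.
\end{equation}

\subsection{Orthogonality conditions and modulation equations}
Let $Q$ be nondegenerate. The Lie algebra of $G$ consists of the vector fields $X=(a+Ax)\cdot\nabla$ with $A$ skew-symmetric. Fix a subspace $\mathfrak m$ which $X\mapsto XQ$ maps bijectively onto $\ker L_+$. In the radial setting $\mathfrak m=\{0\}$. Since $gQ\rightharpoonup0$ as $g\to\infty$ in $G$, the orbit $\cS$ is an embedded submanifold. On any time interval where $d_Q$ is small enough, we can write
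\[
 \vec u(t)=g(t)(\vec Q+\uv(t)),\qquad \uv=(v_1,v_2),\qquad v_1\perp\ker L_+,\qquad\|\uv\|_\HH\simeq d_Q,
\]
with $g\in C^1$ and $X:=g^{-1}\dot g\in\mathfrak m$. Indeed, the implicit function theorem provides $g$ at one time. The equations for $\uv$ are
\[
 \dot v_1=v_2-X(Q+v_1),\qquad \dot v_2=-L_+v_1+N(v_1)-Xv_2,
\]
so the orthogonality is preserved precisely when
\[
 \LR{XQ|\psi}-\LR{v_1|X\psi}=\LR{v_2|\psi}\qquad\text{for all }\psi\in\ker L_+ .
\]
For small $v_1$ this determines $X\in\mathfrak m$, hence an ODE for $g$, and it gives
\begin{equation}\label{mod}
 |X(t)|\lec d_Q(t).
\end{equation}

Let $\lambda_j:=\LR{v_1|\rho_j}$ and $\mu_j:=\LR{v_2|\rho_j}$. Because $XQ\perp\rho_j$,
\begin{equation}\label{hyp}
 \dot\lambda_j=\mu_j+O(d_Q^{1+\theta}),\qquad\dot\mu_j=k_j^2\lambda_j+O(d_Q^{1+\theta}).
\end{equation}
The energy has the expansion
\[
 E(\vec u)-E(\vec Q)=\tfrac12\|v_2\|_2^2+\tfrac12\LR{L_+v_1|v_1}+O(\|\uv\|_\HH^{2+\theta}),
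\]
and $L_+$ is coercive in $H^1$ on the orthogonal complement of $\ker L_+$ and the $\rho_j$. Therefore, with $\lambda=(\lambda_j)_j$,
\begin{equation}\label{dom}
 d_Q\lec\cE(u)+|\lambda|,\qquad \cE(u)\lec d_Q .
\end{equation}

\section{Ejection and the limiting solution}

The following lemma fixes the small constant $\delta_H$. It is the form of the ejection lemma of \cite{NS1,KNS2} suited to several unstable modes.

\begin{lem}\label{lem:eject}
Let $Q$ be nondegenerate and $\delta_H$ small enough. If $d_Q\le\delta_H$ on $[T_1,T_2]$, then \eqref{onepass} holds on $[T_1,T_2]$.
\end{lem}
\begin{proof}
By \eqref{hyp}, the modes $\lambda_j^\pm:=k_j\lambda_j\pm\mu_j$ satisfy $\dot\lambda_j^\pm=\pm k_j\lambda_j^\pm+O(\delta_H^\theta d_Q)$. Integrate $\lambda_j^+$ from $T_2$ and $\lambda_j^-$ from $T_1$. Denoting the bracket in \eqref{onepass} by $B(t)$, we obtain from \eqref{dom}
\[
 d_Q(t)\lec B(t)+\delta_H^\theta\int_{T_1}^{T_2}e^{-k|t-s|}d_Q(s)\,ds .
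\]
If $B$ vanishes, then $u$ is static. Otherwise $B(s)\le e^{k|t-s|/2}B(t)$ gives $\sup(d_Q/B)\le C+C\delta_H^\theta\sup(d_Q/B)$, and the last term can be absorbed.
\end{proof}

\begin{lem}\label{lem:limit}
Let $Q$ be nondegenerate, and let $u_n$ be solutions on $[\tau_n,0]$ whose distances $d_n$ to $\cS$ satisfy
\[
 d_n(\tau_n)\to0,\qquad d_n\le\delta_H\ \text{ on }[\tau_n,0],\qquad d_n(0)=\delta_H .
\]
After passing to a subsequence and applying elements of $G$, we have $\vec u_n(0)\to\vec U(0)$ strongly in $\HH$. Here $U$ is a nonstatic solution on $(-\infty,0]$, which stays within distance $\delta_H$ of $\cS$ and satisfies $\|\vec U(t)-\vec Q\|_\HH\lec e^{kt/2}$.
\end{lem}
\begin{proof}
Continuous dependence near $\vec Q$ forces $\tau_n\to-\infty$. Also $E(\vec u_n)\to E(\vec Q)$. So Lemma~\ref{lem:eject} yields $\limsup_nd_n(t)\lec e^{kt/2}$ for each $t\le0$. Normalize the modulation parameters by $g_n(0)=\mathrm{id}$. By \eqref{mod}, $g_n(t)$ is bounded in $G$ for each $t$.

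The $\vec u_n$ are bounded in $\HH$ and equicontinuous in $L^2\times H^{-1}$. Along a subsequence, $\vec u_n(t)\rightharpoonup\vec U(t)$ for all $t\le0$. By Rellich's theorem $U$ solves \eqref{KG}, and it is continuous in $\HH$ by Duhamel's formula. Its distance to $\cS$ is $O(e^{kt/2})$, whence $E(\vec U)=E(\vec Q)$.

For fixed $t$ and large $n$, $\vec u_n(t)$ lies within $Ce^{kt/2}$ of a compact set. Apply Lemma~\ref{lem:slab} to half-spaces in all coordinate directions and let $t\to-\infty$. This shows that $\|\vec u_n(0)\|_{\HH(|x|>R)}\to0$ as $R\to\infty$, uniformly in $n$. Thus $u_n(0)\to U(0)$ in $L^{p+1}$. As the energies converge, so do the norms in $\HH$, and the convergence is strong.

In particular $\operatorname{dist}(\vec U(0),\cS)=\delta_H$. Finally, by \eqref{mod} the parameter $g(t)$ of $U$ has a limit $g_\infty$ as $t\to-\infty$, and $\|\vec U(t)-g_\infty\vec Q\|_\HH\lec e^{kt/2}$. We apply $g_\infty^{-1}$ to all the solutions.
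\end{proof}

From here to the end of Section~\ref{sec:rigid}, neither nondegeneracy nor symmetry is used.

\begin{lem}\label{lem:lead}
Suppose that $U\not\equiv Q$ is a solution with $\|\vec U(t)-\vec Q\|_\HH\lec e^{\kappa t}$ for $t\le0$, where $\kappa>0$. Then there are $0<k_*<k'$ and $Y\ne0$ such that $L_+Y=-k_*^2Y$ and
\[
 \|\vec U(t)-\vec Q-e^{k_*t}(Y,k_*Y)\|_\HH\lec e^{k't}\qquad(t\le0).
\]
\end{lem}
\begin{proof}
Let $r=U-Q$. Gronwall's inequality gives $0<\|\vec r(0)\|_\HH\le e^{C|t|}\|\vec r(t)\|_\HH$. So the supremum $k_*$ of all admissible $\kappa$ is finite. By \eqref{Nest}, $\ddot r+L_+r=O(e^{k't})$ in $L^2$ for some $k'>k_*$. We may choose $k'$ so that no $k_j$ lies in $(k_*,k']$.

On the spectral subspace $L_+\ge0$ the linear flow grows at most linearly in $\HH$. Duhamel's formula from $-\infty$ shows that this part of $\vec r$ is $O(e^{k't})$. The ODE for the remaining components gives $\LR{r|\rho_j}=c_je^{k_jt}+O(e^{k't})$, and likewise for the time derivative. By the definition of $k_*$, we have $c_j=0$ if $k_j<k_*$, and $c_j\neq0$ for some $j$ with $k_j=k_*$.
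\end{proof}

\section{The localized center of energy}

Let $u$ be a solution with $\|\vec u\|_\HH\le M$ on an interval containing $0$. For $y\in\R$ put
\[
 m(t,y):=\|\vec u(t)\|^2_{\HH(x_1>y)} .
\]
For a density $\phi$, write $\ov\phi(t,y):=\int\phi(t,y,x')\,dx'$, and let $\Box:=\p_t^2-\p_y^2$. By local conservation of energy there is a $C^1$ function $\sigma(t,y)$ with $\sigma(0,0)=0$ and
\begin{equation}\label{sigma}
 \p_t\sigma=-\int_{x_1>y}\dot u\,\p_1u\,dx,\qquad\p_y\sigma=-\int_{x_1>y}e\,dx,\qquad\text{so}\quad|\nabla\sigma|\lec m .
\end{equation}
For decaying solutions $\sigma$ is, up to a constant, the half-space center of energy $\int(x_1-y)_+e\,dx$.

The Lagrangian density is
\[
 \mathcal L:=\dot u^2-e=\tfrac14(\p_t^2-\Delta)u^2-c_p|u|^{p+1},
\]
where the second equality comes from \eqref{KG}. Local conservation of momentum gives $\p_t^2\sigma=\ov{(\p_1u)^2}+\ov{\mathcal L}$. We also have $\p_t\p_y\sigma=\ov{\dot u\,\p_1u}$ and $\p_y^2\sigma=\ov{\dot u^2}-\ov{\mathcal L}$. Hence for $|w|\le1$ we get the virial inequality
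\begin{equation}\label{virial}
 (\p_t+w\p_y)^2\sigma=\ov{(\p_1u+w\dot u)^2}+(1-w^2)\ov{\mathcal L}
 \ge(1-w^2)\Big[\tfrac14\Box\ov{u^2}-c_p\ov{|u|^{p+1}}\Big].
\end{equation}
Eliminating $|u|^{p+1}$ from $e$ by the same identity, we find
\begin{equation}\label{pos}
 \p_y^2\sigma=\ov e\ \ge\ c_p\,\ov{e_0}-\frac1{2(p+1)}\Box\ov{u^2}.
\end{equation}
Thus the energy density becomes coercive after averaging over a large region of space-time, however large the solution is. Fix an even $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$ and $\int\chi=1$, and let $\gamma:=\theta/(6+\theta)$.

\begin{lem}\label{lem:convex}
Let $[a,b]$ be a subinterval whose length $T$ is at least a constant $T_0(M)$. Let $y(t)=y_0+wt$ with $|w|\le1$, and put
\[
 S(t):=\sigma(t,y(t)),\qquad m_*:=\sup_{a\le t\le b}m\big(t,y(t)-3T^{1-\gamma}\big).
\]
Then for $a\le t\le b$,
\[
 S(t)\le\frac{b-t}TS(a)+\frac{t-a}TS(b)+C(M)\,m_*T^{1-\gamma}.
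\]
\end{lem}
\begin{proof}
We may assume $m_*>0$. Define $\ell$ by $\ell^3=T^{1-\gamma}$, so that $\ell^{6+\theta}=T^2$ and $\ell$ is large. All points $(s,y')$ used below satisfy $y'\ge y(s)-3\ell^3$. At such points $|\nabla\sigma|\le C_1m_*$ by \eqref{sigma}. Let $\sigma_\ell$ be the convolution of $\sigma$ with $\ell^{-2}\chi(t/\ell)\chi(y/\ell)$. With $\Lambda:=C_1m_*\ell^{-3}$, define for $a+\ell\le t\le b-\ell$
\[
 \Sigma(t):=\max_{|z|\le2\ell^3}\big[\sigma_\ell(t,y(t)+z)-\Lambda z^2\big].
\]
Every maximizer has $|z|\le\ell^3$, and $|\Sigma-S|\lec m_*\ell^3$.

Fix $t$ and a maximizer $z$, and let $y:=y(t)+z$. We claim that $u$ is small near $(t,y)$. Comparing with $z\pm8\ell$ gives
\[
 \sigma_\ell(t,y+8\ell)+\sigma_\ell(t,y-8\ell)-2\sigma_\ell(t,y)\le128\Lambda\ell^2\lec m_*/\ell .
\]
The left side equals $\iint\Psi\,\ov e\,dy'ds$, where
\[
 \Psi(s,y')=\chi\Big(\frac{s-t}\ell\Big)\psi\Big(\frac{y'-y}\ell\Big),\qquad\psi:=(8-|\cdot|)_+*\chi .
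\]
Note that $\psi\ge2$ on $[-5,5]$ and $|\Box\Psi|\lec\ell^{-2}$. So \eqref{pos} yields $\iint\Psi\,\ov{e_0}\lec m_*/\ell$. Hence there is $s$ with $|s-t|\le\ell$ and
\[
 \|\vec u(s)\|^2_{\HH(|x_1-y|<5\ell)}\lec m_*\ell^{-2}.
\]
This is small, because $m_*\le M^2$. By Lemma~\ref{lem:slab}, the same bound holds on $|x_1-y|<3\ell$ for \emph{all} $|s-t|\le\ell$. This proves the claim.

We now mollify \eqref{virial} and use the Sobolev inequality on that slab:
\[
 (\p_t+w\p_y)^2\sigma_\ell(t,y)\ge-C\ell^{-3}\,m_*\ell^{-2}-C\ell^{-1}(m_*\ell^{-2})^{\frac{p+1}2}\ge-Cm_*\ell^{-3-\theta}=:-A .
\]
The smooth function $s\mapsto\sigma_\ell(s,y(s)+z)-\Lambda z^2$ lies below $\Sigma$, touches it at $s=t$, and has second derivative at least $-A$ there. As $t$ was arbitrary and $\Sigma$ is continuous, $\Sigma(t)+At^2/2$ is convex. Finally $AT^2\lec m_*\ell^3$, and $S$ is Lipschitz with constant $O(m_*)$, which takes care of the two end intervals of length $\ell$.
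\end{proof}

\section{Exponential tails}\label{sec:tails}

We call a global solution $U$ \emph{confined} if it is bounded in $\HH$ and, for some $\kappa>0$,
\begin{equation}\label{confined}
 \|\vec U(t)-\vec Q\|_\HH\lec e^{\kappa t}\ \ (t\le0),\qquad
 \limsup_{t\to\infty}\frac{\sigma(t,wt)}t\le0\ \ (0<w<1).
\end{equation}
In this section $U$ is confined, $m$ and $\sigma$ refer to $U$, and constants may depend on $U$. For $t\le0$ and large $y$, apply Lemma~\ref{lem:slab} from the time $t-y/2$ on the half-space $x_1>y/2$. Then apply it again from time $0$. This gives, for some $c>0$,
\begin{equation}\label{causal}
 m(t,t_++y)\lec e^{-cy}\qquad(t\in\R,\ y\ge0).
\end{equation}
So we may add a constant to $\sigma$ and assume in this section that $\sigma=\int(x_1-y)_+e\,dx$. The goal is to replace $t_+$ in \eqref{causal} by an arbitrarily small multiple of $t_+$.

\begin{lem}\label{lem:rapid}
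For all $\beta\ge0$ and $w>0$,
\begin{equation}\label{rapid}
 m(t,y)\le C_{\beta,w}\,y^{-\beta}\qquad(t\ge0,\ y\ge\max(wt,1)).
\end{equation}
\end{lem}
\begin{proof}
The case $\beta=0$ is clear. Assuming \eqref{rapid} for some $\beta$ and all $w$, we prove it for $\beta+\gamma$. By \eqref{causal} and the monotonicity of $m$ in $y$, it suffices to show that $m(t,4wt)\lec t^{-\beta-\gamma}$ for fixed $w\in(0,1/4)$ and large $t$. Constants may depend on $w$. Put $\ell:=wt$.

We first show that
\begin{equation}\label{sigbd}
 \sigma(T,y)\le Ct^{1-\beta-\gamma}\qquad(|T-t|\le\ell,\ \ \ell\le y\le3\ell).
\end{equation}
Let $S(s):=\sigma(s,y_0+ws/2)$, where the line passes through $(T,y)$, so that $y_0\simeq t$. Let $s_0=0$ and $s_j=2^{j-1}T$ for $j\ge1$, and let $D_j$ be the difference quotient of $S$ on $[s_j,s_{j+1}]$. Apply Lemma~\ref{lem:convex} on $[s_j,s_{j+2}]$. For large $t$ the shift in the definition of $m_*$ is at most $\frac12(y_0+ws/2)$ there, so $m_*\lec(2^jt)^{-\beta}$ by \eqref{rapid}. We obtain
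\[
 D_j\le D_{j+1}+C(2^jt)^{-\beta-\gamma}.
\]
By \eqref{confined} and the Lipschitz continuity of $\sigma$, we have $\liminf_jD_j\le0$. Hence $D_0\le Ct^{-\beta-\gamma}$. Since $S(0)=O(e^{-cy_0})$, this proves \eqref{sigbd}.

Now test \eqref{pos} against $\Psi(s,y')=\chi((s-t)/\ell)\,\psi(y'/\ell)$, where $\psi:=(\cdot-2)_+*\chi$. This $\psi$ is supported in $[1,\infty)$ and is at least $1$ on $[3,\infty)$. By \eqref{sigbd}, $\iint\Psi\,\ov e\le Ct^{1-\beta-\gamma}$. By \eqref{rapid} and \eqref{causal},
\[
 \iint|\Box\Psi|\,\ov{U^2}\lec\ell^{-1}\sup_{|s-t|\le\ell}\Big[m(s,\ell)+\ell^{-1}\int_\ell^\infty m(s,y')\,dy'\Big]\lec t^{-1-\beta}.
\]
Thus $m(s,3\ell)\lec t^{-\beta-\gamma}$ for some $s$ with $|s-t|\le\ell$. Lemma~\ref{lem:slab} gives the same bound for $m(t,4\ell)$.
\end{proof}

\begin{lem}\label{lem:exp}
For every $\epsilon>0$ there is $\alpha_0>0$ such that
\[
 \|e^{\alpha x_1}U(t)\|_{H^1}\lec e^{\epsilon\alpha t_+}\qquad(t\in\R,\ 0\le\alpha\le\alpha_0).
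\]
\end{lem}
\begin{proof}
We may assume $\epsilon<1$. Let $w:=\epsilon/3$. By \eqref{causal} it suffices to prove $m(t,3w(t+R))\le e^{-cR}$ for all $t\ge0$ and all large $R$. For $R\ge1/w$ and $2w\le\nu\le3w$, define
\[
 \cM(\nu):=\sup_{t\ge0}m(t,\nu(t+R))^{1/2},\qquad q:=\frac{p+1}2>1 .
\]
We claim that there are $C_0,c_0>0$, independent of $R,\nu,h$, such that
\begin{equation}\label{rec}
 \cM(\nu+h)\le C_0\cM(\nu)^q+C_0e^{-c_0h^2R}\qquad(2w\le\nu<\nu+h\le3w).
\end{equation}

\smallskip\noindent\textbf{Step 1}: Two Duhamel formulas.
Let $\tilde U:=\zeta(x_1-wt)U$, where $\zeta$ is smooth, vanishes on $(-\infty,0]$, and equals $1$ on $[1,\infty)$. Put
\[
 \omega:=\sqrt{1-\Delta},\qquad z:=(\p_t-i\omega)\tilde U,\qquad F:=(\p_t^2+\omega^2)\tilde U .
\]
Then $\|z(s)\|_2+\|F(s)\|_2\lec m(s,ws)^{1/2}$, which decays faster than any power of $s$ by Lemma~\ref{lem:rapid}. Hence
\[
 z(t)=e^{-it\omega}z(0)+\int_0^te^{i(s-t)\omega}F(s)\,ds=-\int_t^\infty e^{i(s-t)\omega}F(s)\,ds .
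\]
Let $V(\xi):=\xi_1/\omega(\xi)$ be the group velocity in the direction $x_1$. Define the Fourier multipliers
\[
 \Pi_\pm(\xi):=\Phi\big(\pm\sqrt R\,(V(\xi)-\nu-h/2)\big),\qquad\Phi(a):=\pi^{-1/2}\int_{-\infty}^ae^{-s^2}ds ,
\]
which satisfy $\Pi_++\Pi_-=1$. We represent $\Pi_-z(t)$ by the first Duhamel formula and $\Pi_+z(t)$ by the second.

On $x_1>(\nu+h)(t+R)$ we have $\tilde U=U$. There $\dot U$, $U$ and $\nabla U$ are, up to sign, real or imaginary parts of $Bz$, where $B$ is one of $1$, $\omega^{-1}$, $\p_j\omega^{-1}$. So it suffices to bound $Bz(t)$ in $L^2$ of this half-space.

Split $F(s)=F^++F^-$, where $F^+$ is the restriction to $x_1>\nu(s+R)$. On that set $F=f(U)$, so
\[
 \|F^+(s)\|_2\lec m(s,\nu(s+R))^{p/2}\le\cM(\nu)^q\,m(s,ws)^{(p-q)/2}.
\]
The last factor is integrable in $s$. The total contribution of $F^+$ is therefore $O(\cM(\nu)^q)$.

\smallskip\noindent\textbf{Step 2}: The contribution of $F^-$ and $z(0)$.
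The symbols $\omega,V,B,\Pi_\pm$ are holomorphic in $\xi_1$ for $|\Im\xi_1|\le1/2$, and $B,V,\p_1V$ are bounded there. For a multiplier which is bounded on this strip, conjugation by $e^{\alpha x_1}$ replaces $\xi$ by $\xi^\alpha:=(\xi_1+i\alpha,\xi')$. For real $a,b$ we have $|\Phi(a+ib)|\le\exp(b^2-\min(a,0)^2)$. Consequently, for real $\xi$ and $0\le\alpha\le1/2$,
\[
 |\Im\omega(\xi^\alpha)-\alpha V(\xi)|\lec\alpha^2,\qquad|\Pi_\pm(\xi^\alpha)|\le\exp(CR\alpha^2-RD_\pm^2/2),
\]
where $D_\pm:=(\mp(V(\xi)-\nu-h/2))_+$.

Fix $s$, and let $\pm$ be the sign of $s-t$. Put
\[
 H:=\max(s,t)+R,\qquad b:=c_1h,\qquad\alpha:=bR/H\le b,
\]
with a small constant $c_1$. We have $\|e^{\alpha x_1}F^-(s)\|_2\le e^{\alpha\nu(s+R)}\|F(s)\|_2$. So the norm of $B\Pi_\pm e^{i(s-t)\omega}F^-(s)$ in $L^2(x_1>(\nu+h)(t+R))$ is at most $C\|F(s)\|_2\sup_\xi e^{\Theta}$, where
\[
 \Theta=\alpha(s-t)(\nu-V(\xi))-\alpha h(t+R)+CH\alpha^2-RD_\pm^2/2 .
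\]
If $s>t$, we use $\nu-V\le-h/2+D_+$. If $s<t$, we use $V-\nu\le h/2+D_-$. In both cases the first two terms of $\Theta$ add up to at most $\alpha H(-h/2+D_\pm)$. Since $\alpha H=bR$,
\[
 \Theta\le R\big(-bh/2+bD_\pm-D_\pm^2/2+Cb^2\big)\le R(-bh/2+C'b^2)\le-c_0h^2R
\]
if $c_1$ is small. Now integrate in $s$. The term $z(0)$ is estimated like a source at $s=0$, because $\|e^{\alpha x_1}z(0)\|_2\lec1$ for small $\alpha$ by \eqref{causal}. This proves \eqref{rec}.

\smallskip\noindent\textbf{Step 3}: Iteration.
Fix $q'\in(1,q)$, and $A_0>0$ so large that $2C_0e^{-qA}\le e^{-q'A}$ for $A\ge A_0$. Put
\[
 A_j:=(q')^jA_0,\qquad h_j:=\Big(\frac{qA_j}{c_0R}\Big)^{1/2},\qquad\nu_j:=2w+\sum_{i<j}h_i .
\]
For large $R$, Lemma~\ref{lem:rapid} gives $\cM(\nu_0)\le e^{-A_0}$. By \eqref{rec} and induction, $\cM(\nu_j)\le e^{-A_j}$ as long as $\nu_j\le3w$. For the last such $j$ we have $w<\sum_{i\le j}h_i\lec(A_j/R)^{1/2}$. Hence $\cM(3w)\le e^{-A_j}\le e^{-cR}$.
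\end{proof}

\section{Exclusion of a confined solution}\label{sec:rigid}

For $\epsilon,\kappa,A>0$ consider the open convex set of exponents
\[
 \Omega_A:=\{(\beta,\alpha)\mid0<\alpha<A,\ \ \epsilon\alpha<\beta<\kappa/2\}.
\]

\begin{lem}\label{lem:div}
Let $A<A'$ and $(\p_t^2-\Delta+1)r=F$ on $\R^{1+d}$. Suppose that $e^{\alpha x_1-\beta t}F\in L^2_{t,x}$ for all $(\beta,\alpha)\in\Omega_{A'}$, and that
\begin{equation}\label{adm}
 e^{\alpha x_1-\beta t}r\in L^2_tH^1_x\qquad\text{for all }(\beta,\alpha)\in\Omega_A .
\end{equation}
Then \eqref{adm} holds with $A'$ in place of $A$.
\end{lem}
\begin{proof}
Let $\tilde r(s,\zeta,\xi'):=\int e^{-st+\zeta x_1-i\xi'\cdot x'}r\,dx\,dt$, and define $\tilde F$ likewise. For almost every $\xi'$ these are holomorphic in $(s,\zeta)$ on the tubes where $\Re(s,\zeta)$ belongs to $\Omega_A$ and to $\Omega_{A'}$, respectively. On the smaller tube,
\[
 \Gamma\tilde r=\tilde F,\qquad\Gamma(s,\zeta):=s^2-\zeta^2+\LR{\xi'}^2 .
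\]
The zeros of $\Gamma$ with $\Re s,\Re\zeta>0$ are the points
\[
 (s,\zeta)=\LR{\xi'}\big(\sinh(a+ib),\cosh(a+ib)\big),\qquad a>0,\quad|b|<\pi/2 .
\]
Their real parts are $\LR{\xi'}\cos b\,(\sinh a,\cosh a)$. Start from a zero in the larger tube and increase $|b|$ towards $\pi/2$. The real part moves along a ray to the origin, so it stays in $\Omega_{A'}$ and eventually enters $\Omega_A$. There $\tilde F$ vanishes on the zero set. By the identity theorem in the variable $a+ib$, it vanishes at the initial zero too. Since $\nabla\Gamma\neq0$ on the larger tube, $\tilde F/\Gamma$ is a holomorphic extension of $\tilde r$ to it.

To estimate the extension we use Malgrange's inequality. If $\Gamma$ is a polynomial of degree at most two and $W$ is holomorphic on a ball $B_\varrho(Z)\subset\mathbb C^2$, then
\[
 \sum_{|j|\le2}|\p^j\Gamma(Z)|\,|W(Z)|\le C_\varrho\|\Gamma W\|_{L^2(B_\varrho(Z))}.
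\]
Indeed, normalize the sum of derivatives to be $1$. By compactness of this set of polynomials, $|\Gamma|\ge c_\varrho$ on some circle centered at $Z$ which lies in a complex line and in $B_{\varrho/2}(Z)$. Then apply the maximum principle to $W$ and the mean value inequality to $\Gamma W$.

For our $\Gamma$ the sum of derivatives dominates $1+|s|+|\zeta|+|\xi'|$. Square the inequality, integrate in $\Im s$, $\Im\zeta$ and $\xi'$, and use Plancherel's theorem for $\tilde F$. It follows that $(1+|s|+|\zeta|+|\xi'|)\tilde F/\Gamma$ is bounded in $L^2$, locally uniformly in $\Re(s,\zeta)\in\Omega_{A'}$.

A holomorphic function with such bounds on a tube is the Fourier--Laplace transform of a single function with the corresponding weighted $L^2$ bounds \cite[Ch.~III, Theorem~2.3]{SW}. That function is $r$, because the transforms agree on the smaller tube.
\end{proof}

\begin{prop}\label{prop:rigid}
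Let $Q$ be any static solution. The only confined solution is $U\equiv Q$.
\end{prop}
\begin{proof}
Let $r:=U-Q$ and $F:=f(U)-f(Q)$. Fix $\epsilon>0$. Take $\alpha_0$ from Lemma~\ref{lem:exp}, so small that also $e^{\alpha_0x_1}Q\in H^1$. For $\alpha\le\alpha_0/2$ and $t\le0$,
\[
 \|e^{\alpha x_1}r\|_{H^1}\lec\|r\|_{H^1}^{1/2}\|e^{2\alpha x_1}r\|_{H^1}^{1/2}\lec e^{\kappa t/2}.
\]
For $t\ge0$ the left side is $O(e^{\epsilon\alpha t})$. Hence \eqref{adm} holds with $A=\alpha_0/2$.

Suppose that \eqref{adm} holds for some $A$, and let $A':=A+(p-1)\alpha_0$. Given $(\beta,\alpha)\in\Omega_{A'}$, choose $\alpha'\in[0,(p-1)\alpha_0]$ with $0<\alpha-\alpha'<A$. We have $|F|\lec(|U|+|Q|)^{p-1}|r|$. By H\"older, Sobolev and Lemma~\ref{lem:exp},
\begin{align*}
 \|e^{\alpha x_1}F(t)\|_2&\lec\big\|e^{\frac{\alpha'x_1}{p-1}}(|U|+|Q|)\big\|_{2p}^{p-1}\,\|e^{(\alpha-\alpha')x_1}r\|_{2p}\\
 &\lec e^{\epsilon\alpha't_+}\|e^{(\alpha-\alpha')x_1}r(t)\|_{H^1}.
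\end{align*}
Both $(\beta,\alpha-\alpha')$ and $(\beta-\epsilon\alpha',\alpha-\alpha')$ lie in $\Omega_A$. Using the first for $t<0$ and the second for $t>0$, we get $e^{\alpha x_1-\beta t}F\in L^2_{t,x}$. By Lemma~\ref{lem:div}, \eqref{adm} holds for $A'$, and by induction it holds for every $A$. Since $\epsilon$ was arbitrary,
\begin{equation}\label{super}
 \int_{-\infty}^0\|e^{\alpha x_1}r(t)\|_2^2\,dt<\infty\qquad\text{for all }\alpha>0 .
\end{equation}

Assume now that $r\not\equiv0$, and let $Y,k_*,k'$ be given by Lemma~\ref{lem:lead}. For $\alpha,n,R\ge1$, \eqref{super} provides $t\in[-nR-1,-nR]$ with $\|r(t)\|_{L^2(x_1>R)}\le C_\alpha e^{-\alpha R}$. Thus
\[
 \|Y\|_{L^2(x_1>R)}\lec e^{-(k'-k_*)nR}+C_\alpha e^{(k_*n-\alpha)R}.
\]
Taking first $n$ and then $\alpha$ large, we see that $e^{\tau x_1}Y\in L^2$ for all $\tau\ge0$. By the eigenvalue equation, $e^{\tau x_1}Y\in H^2$ as well.

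Let $\phi(x_1):=\tau x_1+\LR{x_1}$ with $\tau$ large. Then $Z:=e^\phi Y\in H^2$ solves
\[
 (-\Delta+1+k_*^2-\phi'^2)Z+(2\phi'\p_1+\phi'')Z=f'(Q)Z .
\]
Take the square of the $L^2$ norm, keep only the cross term on the left, and integrate by parts:
\[
 \int4\phi''(\p_1Z)^2+(4\phi''\phi'^2-\phi'''')Z^2\,dx\le\int f'(Q)^2Z^2\,dx .
\]
Here $\phi''=\LR{x_1}^{-3}$, $\phi'\ge\tau-1$, and $|\phi''''|+f'(Q)^2\lec\phi''$ uniformly in $\tau$. For large $\tau$ this forces $Z=0$, contradicting $Y\ne0$.
\end{proof}

\section{The one-pass theorem}

\begin{proof}[Proof of Theorem~\ref{thm:rad}]
Suppose that the assertion fails for some $M$ and a sequence $\eta_n\to0$. Translating time so that $t_0=0$, we obtain solutions $u_n$ as in Lemma~\ref{lem:limit}. They exist up to times $T_n\to\infty$, and for some $x_n\in\R^d$,
\begin{equation}\label{return}
 \|\vec u_n(T_n)\|_\HH\le M,\qquad\|\vec u_n(T_n)\|_{\HH(|x-x_n|>\eta_nT_n)}\le\eta_n .
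\end{equation}
Moreover $E(\vec u_n)\to E(\vec Q)>0$ and $P(\vec u_n)\to0$. Let $U$ be the limit from Lemma~\ref{lem:limit}. By Lemma~\ref{lem:bound} the $u_n$ are uniformly bounded on $[0,T_n]$. Hence $U$ is global and bounded, and $\vec u_n\to\vec U$ in $\HH$ locally uniformly in $t\ge0$. We show that $U$ is confined, which contradicts Proposition~\ref{prop:rigid}.

As in \cite{KNS2}, we first locate $x_n$ by means of the center of energy. Let $\sigma_n$ be the function \eqref{sigma} of $u_n$. Since $\{\vec u_n(0)\}$ is precompact, Lemma~\ref{lem:slab} shows that $\|\vec u_n(t)\|_{\HH(|x_1|>t+R)}\to0$ as $R\to\infty$, uniformly in $n$ and $t\in[0,T_n]$. Up to errors which vanish in this limit, $(\p_t\sigma_n,\p_y\sigma_n)$ therefore equals $(0,0)$ on the line $y=t+R$. On the line $y=-t-R$ it equals $-(P_1(\vec u_n),E(\vec u_n))$. Integrate along these lines, and let first $n\to\infty$ and then $R\to\infty$. This gives
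\[
 \sigma_n(T_n,T_n)=o(T_n),\qquad\sigma_n(T_n,-T_n)=E(\vec Q)T_n+o(T_n).
\]
Let $y_n$ be the first coordinate of $x_n$. By \eqref{return},
\[
 \p_y\sigma_n(T_n,y)=-E(\vec Q)1_{\{y<y_n\}}+o(1)\qquad\text{uniformly in }|y-y_n|>\eta_nT_n,
\]
and $\p_y\sigma_n$ is bounded everywhere. Integration over $[-T_n,T_n]$ shows that $y_n=o(T_n)$. Integration over $[wT_n,T_n]$ then gives
\begin{equation}\label{end}
 \sigma_n(T_n,wT_n)=o(T_n)\qquad(0<w<1).
\end{equation}

Next we carry this information back to fixed times. For $T_0\le t\le t'\le\min(2t,T_n)$, Lemma~\ref{lem:convex} on $[0,t']$ yields
\[
 \frac{\sigma_n(t,wt)}t\le\frac{\sigma_n(t',wt')}{t'}+Ct^{-\gamma}.
\]
The errors are summable over dyadic times, so the same inequality holds with $t'=T_n$ and a larger $C$. Letting $n\to\infty$ and using \eqref{end}, we find $\sigma(t,wt)\le Ct^{1-\gamma}$ for $U$ and all $t\ge T_0$. Thus $U$ is confined.
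\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:eject} it suffices to show that $d_Q<\delta_H$ on $[T_1,T_2]$ when $\delta_*$ is small. If not, there are solutions $u_n$ whose distance to $\cS$ tends to $0$ at the endpoints $T_1^n<0<T_2^n$ and first reaches $\delta_H$ at $t=0$. Continuous dependence, applied backward from $T_2^n$, gives $T_2^n\to\infty$. For suitable $x_n$ and every $\eta>0$ we then have
\[
 \|\vec u_n(T_2^n)\|_{\HH(|x-x_n|>\eta T_2^n)}\to0 .
\]
This contradicts Theorem~\ref{thm:rad} with $M=\|\vec Q\|_\HH+1$. The last assertion of the theorem follows from \eqref{dom}.
\end{proof}

We decrease $\delta_*$ so that the bound in Theorem~\ref{thm:main} is at most $\delta_H/2$. Then, for any solution and any $t_1<t_0$,
\begin{equation}\label{noreturn}
 d_Q(t_1)\le\delta_*,\ \ d_Q(t_0)>\delta_H/2\quad\Longrightarrow\quad d_Q(t)>\delta_*\ \text{ for all }t\in[t_0,T_+).
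\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:homo}]
We have $E(\vec u)=E(\vec Q)$. By Theorem~\ref{thm:main}, $u$ is bounded near $T_-$, so $T_-=-\infty$. Letting $T_1\to-\infty$ in \eqref{onepass} gives $d_Q(t)\lec e^{kt/2}$ for very negative $t$, and \eqref{mod} gives the convergence.

If $d_Q$ never reached $\delta_H$, then $u$ would be global and Lemma~\ref{lem:eject} would give $d_Q\equiv0$. So there is a first time $t_0$ with $d_Q(t_0)=\delta_H$. Suppose that $\vec u(t_n)$ is precompact modulo translations for some $t_n\to T_+$. Then $T_+=\infty$, and Theorem~\ref{thm:rad} fails for $T_2=t_n$ with $n$ large.
\end{proof}

\section{Blow-up and global existence after ejection}

In this section $Q$ is the ground state, and we prove Corollary~\ref{cor:nine}. Here $J=1$, and $\rho:=\rho_1$ is positive and radial. We use the following variational facts \cite{PS,Lions,Kw}. If $\varphi\ne0$ and $K(\varphi)\le0$, then $\|\varphi\|_{H^1}\ge\|Q\|_{H^1}$. Every sequence with $\|\varphi_n\|_{H^1}\to\|Q\|_{H^1}$ and $K(\varphi_n)\to0$ has a subsequence which converges in $H^1$ to $\pm Q$ after translation. Also,
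\begin{equation}\label{EK}
 E(\vec u)=\tfrac12\|\dot u\|_2^2+c_p\|u\|_{H^1}^2+\frac{K(u)}{p+1}.
\end{equation}
These imply the existence of $\e,\kappa_0>0$ such that
\begin{equation}\label{gap}
 E(\vec u)<E(\vec Q)+\e^2,\ \ d_Q\ge\delta_*\quad\Longrightarrow\quad K(u)\le-\kappa_0\ \text{ or }\ K(u)\ge0 .
\end{equation}
Indeed, along a sequence with $K\to0$ from below and $\limsup E\le E(\vec Q)$, \eqref{EK} gives $\|\dot u\|_2\to0$ and $\|u\|_{H^1}\to\|Q\|_{H^1}$, hence $d_Q\to0$. We decrease $\e$ so that $C\e<\delta_*$.

\subsection{The trichotomy}
Suppose first that $d_Q\le\delta_*$ along a sequence of times tending to $T_+$. By Theorem~\ref{thm:main} the solution is bounded near $T_+$, so $T_+=\infty$. Letting $T_2\to\infty$ along that sequence in \eqref{onepass} gives (T).

Otherwise $d_Q>\delta_*$ near $T_+$, and by continuity one of the alternatives in \eqref{gap} holds throughout. If $K\ge0$, then \eqref{EK} bounds the solution, and we have (G). Suppose that $K\le-\kappa_0$ and $T_+=\infty$. We use the concavity argument of \cite{Lev,PS}. By \eqref{levine}, $h=\|u\|_2^2$ satisfies $\ddot h\ge2\kappa_0$, so $h\to\infty$ and eventually $\dot h>0$. Again by \eqref{levine}, eventually
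\[
 h\ddot h\ge(p+3)\|u\|_2^2\|\dot u\|_2^2\ge\tfrac{p+3}4\dot h^2 .
\]
Then $h^{-(p-1)/4}$ is positive, concave and strictly decreasing on a half-line, which is impossible. So $K\le-\kappa_0$ leads to (B).

\subsection{The nine combinations}
Take the data $(Q+s\rho,0)$ or $(Q,s\rho)$ with small $s>0$, so that $\cE(u)\lec s$. Write $\lambda=\lambda_1$ and $\mu=\mu_1$, and consider the region
\[
 \lambda\ge0,\qquad\mu\ge0,\qquad k\lambda+\mu\ge\min(k,1)s .
\]
There $d_Q\lec k\lambda+\mu$ by \eqref{dom}. We may assume that $\delta_H$ was chosen small enough for \eqref{hyp} to give the following in this region: $\dot\lambda>0$ where $\lambda=0$, $\dot\mu>0$ where $\mu=0$, and $\frac d{dt}(k\lambda+\mu)\ge\frac k2(k\lambda+\mu)$. So the solution remains in the region until $d_Q$ reaches $\delta_H$, which happens at a finite time $t_s$.

Apply Lemma~\ref{lem:limit} to $u(t_s+\cdot)$ along a sequence $s\to0$. The limit $U$ has $\lambda(0)\ge0$ and $E(\vec U)=E(\vec Q)$. As $U$ is not static, $\lambda(t)\ne0$ for $t\le0$ by \eqref{dom}, and $K(U(t))\ne0$ for $t\le0$ by \eqref{EK}. Hence $\lambda>0$ on $(-\infty,0]$, and Lemma~\ref{lem:lead} gives
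\[
 U=Q+ce^{kt}\rho+o(e^{kt})\qquad(t\to-\infty)
\]
with $c>0$. It follows that
\[
 K(U(t))=-(p-1)c\,e^{kt}\LR{Q^p|\rho}+o(e^{kt})<0
\]
for very negative $t$, and so $K(U(0))<0$. Thus $K(u(t_s))<0$ for all small $s$. By \eqref{noreturn} and \eqref{gap}, both $U$ and these solutions $u$ are of type (B) forward in time. For $s<0$ the same argument, with the signs of $\lambda$ and $\mu$ reversed, gives $K>0$ at the exit time and type (G).

We list the types in the order (past, future). By time reversal, for small $s>0$ the data $(Q\pm s\rho,0)$ give (B,B) and (G,G), while $(Q,\pm s\rho)$ give (G,B) and (B,G). The strict inequalities $d_Q(0)<\delta_*$, $d_Q(t_s)>\delta_H/2$ and $\pm K(u(t_s))<0$, together with their backward analogues, persist under small perturbations in $\HH$. So these four sets have nonempty interior. The two limits $U$ give (T,B) and (T,G), their time reversals give (B,T) and (G,T), and $Q$ gives (T,T). This completes the proof of Corollary~\ref{cor:nine}. \qed

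\end{document}
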